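\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title[Coordinate-free flame fronts]{Global solutions and Huygens' principle for coordinate-free flame fronts with exponentially many growing modes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\begin{abstract}
We prove global existence for the coordinate-free model of Frankel and Sivashinsky, a quasilinear fourth-order law of motion for flame surfaces in three-dimensional space, near its instability threshold $\alpha=1$. The initial slope must be small, but the smallness depends neither on $\alpha$ nor on the periods. The periods may be exponentially large in $1/|\alpha-1|$, so that exponentially many modes may be linearly growing in each direction. At the threshold the periods are arbitrary, and the front stays for all time within a bounded distance of the front given by Huygens' construction. The proof replaces the missing maximum principle by a Riccati inequality for a variational upper bound on the Laplacian of the height. This bound allows us to compare Gaussian averages of the front with the Hopf--Lax semigroup on all scales.
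\end{abstract}

\maketitle

\section{Introduction}

We consider a flame front $\Sigma(t)\subset\R^{3}$ that moves with normal velocity
\begin{equation}\label{FS}
V=1+(\alpha-1)\kappa+\beta\Delta_{\Sigma}\kappa+P(\kappa,\mathcal{G}).
\end{equation}
Here $\kappa$ is the sum of the principal curvatures, $\mathcal{G}$ is their product, $\Delta_{\Sigma}$ is the Laplace--Beltrami operator, and $P$ is a linear combination of $\kappa^{2}$, $\mathcal{G}$, $\kappa^{3}$ and $\kappa\mathcal{G}$. The front is a graph $x_{3}=Y(x,t)$ over the torus $\T=\R^{2}/(L_{1}\mathbb{Z}\times L_{2}\mathbb{Z})$, and we write $L=\max\{L_{1},L_{2}\}$.

Laws of this form were derived from the thermal-diffusive model of combustion by Frankel and Sivashinsky \cite{FS87}, \cite{FS88}. In their full model $\beta=\alpha^{2}(\alpha+3)$, and in the simplified one $\beta=4$ and $P=0$. We only require that $\beta>0$ and the coefficients of $P$ vary in a fixed compact set. The weakly nonlinear limit of \eqref{FS} as $\alpha\downarrow1$ is the Kuramoto--Sivashinsky equation \cite{Siv},
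\begin{equation}\label{KS}
\psi_{t}=-\Delta^{2}\psi-\Delta\psi-|\nabla\psi|^{2}.
\end{equation}

The existing theory of the initial value problem for \eqref{FS} concerns finite time intervals. For curves, Ambrose, Hadadifard and Wright \cite{AHW} proved short-time well-posedness and justified the approximation by \eqref{KS}, and they noted that global existence was open. Liu and Ambrose \cite{LA} proved short-time well-posedness for surfaces. Traveling waves are studied in \cite{AAA}, and a related fully nonlinear front equation in \cite{BHLS}. For \eqref{KS} itself, the one-dimensional global theory \cite{Good}, \cite{NST} rests on an energy identity that fails for surfaces. In two dimensions, global solutions were obtained on thin domains \cite{ST}, and for small data when no mode grows \cite{AM19}; see \cite{AMM} for a recent account. The closest earlier work is that of Ambrose and Mazzucato \cite{AM21}, who treated small symmetric solutions of \eqref{KS} with one weakly growing mode in each direction. They raised the questions of allowing more growing modes and of global existence for the coordinate-free models. We address the two questions together.

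A perturbation of the planar front with wavenumber $k$ grows at the linear rate $(\alpha-1)|k|^{2}-\beta|k|^{4}$. For $\alpha>1$ and large periods, the number of growing modes is therefore of order $(\alpha-1)L_{1}L_{2}$. Even when $\alpha=1$, a small slope does not make the problem perturbative. For the surface diffusion flow $V=\Delta_{\Sigma}\kappa$ the slope is scale invariant, and Koch and Lamm \cite{KL} obtained global solutions by a contraction argument. The constant term in \eqref{FS}, however, is a Hamilton--Jacobi nonlinearity that dominates on large scales. By itself it would move the front by Huygens' construction,
\begin{equation}\nonumber
Y^{H}(x,t)=\min_{|x-x'|\leq t}\Big\{Y(x',0)-\sqrt{t^{2}-|x-x'|^{2}}\Big\},
\end{equation}
and this forms creases however small the slope is. Inside a crease the nonlinear and fourth-order terms have the same size, and there is no comparison principle to control them.

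Our main result is the following. A version for a class of equations containing both \eqref{FS} and \eqref{KS} is Theorem \ref{technical} in Section \ref{inductionSection}.

\begin{theorem}\label{main}
There is a constant $C$, and for every $\eta>0$ there is $\delta>0$, with the following property. If $Y_{0}\in C^{\infty}(\T)$ and
\begin{equation}\nonumber
\|\nabla Y_{0}\|_{C^{4}}\leq\delta,\qquad |\alpha-1|\log(2+L)\leq\delta,
\end{equation}
then \eqref{FS} has a unique smooth solution on $[0,\infty)$ with $Y(\cdot,0)=Y_{0}$. For all $t\geq0$,
\begin{equation}\nonumber
\|\nabla Y(t)\|_{C^{3}}\leq\eta,\qquad \|Y(t)-Y^{H}(t)\|_{L^{\infty}}\leq C\big(1+(\alpha-1)^{2}t\big).
\end{equation}
Neither $\delta$ nor $C$ depends on $\alpha$, $L_{1}$ or $L_{2}$.
\end{theorem}

No symmetry is assumed, and the initial height may vary by an amount of order $\delta L$. The weakly nonlinear regime consists of slopes of order $|\alpha-1|^{3/2}$, so the data are in general far outside the range in which \eqref{KS} approximates \eqref{FS}. Data independent of $x_{2}$ give the same theorem for the models of curves studied in \cite{AHW}.

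The proof has two ingredients. The first is the functional
\begin{equation}\label{muDef}
\mu(h)=\sup\left\{\int_{\T}\rho\,\Delta h-\int_{\T}\frac{(\Delta\rho)^{2}}{\rho}\ :\ \rho\in C^{\infty}(\T),\ \rho>0,\ \int_{\T}\rho=1\right\},
\end{equation}
applied to a normalized height $h$. Without the second integral this would be $\max\Delta h$, which satisfies a classical Riccati inequality for Hamilton--Jacobi equations with second-order viscosity; see \cite{Lions}. The second integral restores such an inequality for fourth-order dissipation. Differentiating a supremum over probability densities along a flow is familiar from Perelman's $\lambda$-functional \cite{Per}. We show in addition that the dissipation of $\mu$ is coercive, which lets it absorb the quasilinear terms of \eqref{FS}.

The second ingredient converts the bound on $\mu$ into a bound on the slope. We correct Gaussian averages of $h$ by a multiple of the local curvature energy, and we obtain a subsolution and a supersolution of the first-order equation up to errors that are integrable in time when $\alpha=1$. The idea of treating \eqref{KS} on large scales as an inviscid equation is due, in one dimension, to Giacomelli and Otto \cite{GO}; see also Tadmor \cite{Tad} on vanishing hyperviscosity for Burgers' equation.

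The paper is organized as follows. In Section \ref{formulaSection} we write \eqref{FS} as an equation for the height. Section \ref{localSection} records the local theory and the order in which constants are chosen. We prove the Riccati inequality in Section \ref{lyapunovSection} and the comparison with the Hopf--Lax semigroup in Section \ref{hopfSection}. In Section \ref{inductionSection} we estimate the slope and continue the solution. Section \ref{conclusion} describes what remains open.

\subsection{Formulas for the graph equation}\label{formulaSection}

Let $W=(1+|\nabla Y|^{2})^{1/2}$ and $g^{ij}=\delta_{ij}-Y_{i}Y_{j}/W^{2}$. Subscripts on scalar functions denote derivatives, and repeated indices are summed. With the orientation used in \cite{AHW}, we have $V=-Y_{t}/W$, $\kappa=g^{ij}Y_{ij}/W$, $\mathcal{G}=\det D^{2}Y/W^{4}$, and
\begin{equation}\nonumber
W\Delta_{\Sigma}\kappa=\partial_{i}(Wg^{ij}\partial_{j}\kappa)=\partial_{i}\partial_{j}(Wg^{ij}\kappa)-\partial_{i}\big(\kappa\,\partial_{j}(Wg^{ij})\big).
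\end{equation}
We put $Y(x,t)=-t+2\beta h(x,\beta t)$ and $\eps=|\alpha-1|$. Then \eqref{FS} becomes
\begin{equation}\label{hEq}
h_{t}+\Delta^{2}h+H(\nabla h)=\mathcal{N},\qquad \mathcal{N}=\partial_{i}\partial_{j}F^{ij}+\partial_{i}G^{i}+\eps J+R,
\end{equation}
where
\begin{gather*}
H(p)=\frac{\sqrt{1+4\beta^{2}|p|^{2}}-1}{2\beta^{2}},\qquad
F^{ij}=\delta_{ij}\Delta h-\frac{Wg^{ij}\kappa}{2\beta},\\
G^{i}=\frac{\kappa\,\partial_{j}(Wg^{ij})}{2\beta},\qquad
J=\operatorname{sgn}(1-\alpha)\frac{W\kappa}{2\beta^{2}},\qquad
R=-\frac{WP}{2\beta^{2}}.
\end{gather*}
Our solutions will have small slope, so we may cut off $H(p)-|p|^{2}$ outside a small fixed ball. Writing $A=D^{2}h$, we then have the following three properties, which are all that we use.
\begin{itemize}
\item[(S1)] $H$ is smooth, $H(p)=|p|^{2}+O(|p|^{3})$, and $I\leq D^{2}H\leq4I$ on $\R^{2}$.
\item[(S2)] $F=a(\nabla h)A$ and $J=b(\nabla h)A$ are linear in $A$, with smooth tensor coefficients $a$ and $b$, and $a(0)=0$.
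\item[(S3)] $G$ and $R$ are smooth functions of $(\nabla h,A)$ that vanish at $A=0$ together with their first derivatives in $A$.
\end{itemize}

\section{Local solutions}\label{localSection}

From now on we study \eqref{hEq} under (S1)--(S3), with $0\leq\eps\leq1$. Functions on $\T$ are also regarded as periodic functions on $\R^{2}$.

\begin{proposition}\label{local}
There are constants $\delta_{*}>0$ and $C_{k}$, independent of $\eps$ and of the periods, with the following property. If $h_{0}$ is smooth and $d=\|\nabla h_{0}\|_{C^{4}}\leq\delta_{*}$, then \eqref{hEq} has a unique smooth solution on $[0,2]$ with data $h_{0}$. It satisfies $\|\nabla h(t)\|_{C^{3}}\leq C_{3}d$ on $[0,2]$, and $\|\nabla h(t)\|_{C^{k}}\leq C_{k}d$ on $[1,2]$ for every $k$.
\end{proposition}

\begin{proof}
Let $\mathcal{L}=\Delta^{2}-\eps b(0)D^{2}$. The function $v=h-h_{0}$ should solve
\begin{equation}\nonumber
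v_{t}+\mathcal{L}v=-\mathcal{L}h_{0}+\mathcal{Q}(\nabla h,\dots,D^{4}h),\qquad v(0)=0,
\end{equation}
where $\mathcal{Q}$ is smooth and vanishes to second order at the origin. By the Schauder estimate for parabolic equations \cite{Eid}, the solution operator of $\partial_{t}+\mathcal{L}$ with zero data is bounded from $C^{1/2,1/8}$ to $C^{4+1/2,1+1/8}$ on $\R^{2}\times[0,2]$, uniformly in $\eps$. For small $d$, the contraction mapping theorem gives a solution with norm at most $Cd$ in the latter space, and it gives local uniqueness. Spatial difference quotients of $h$ solve homogeneous linear parabolic equations with H\"older coefficients. Repeated use of the Schauder estimates then gives smoothness and the bounds on $[1,2]$.
\end{proof}

We call a smooth solution \emph{tame} on a time interval if, on that interval,
\begin{equation}\label{tame}
\|\nabla h(t)\|_{C^{k}}\leq C_{k}\delta_{0}\qquad\text{for every }k.
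\end{equation}
Here $\delta_{0}\leq\delta_{*}$ is a small constant, with $C_{3}\delta_{0}\leq1$. For a tame solution, (S2) and (S3) give
\begin{gather}
|F|\leq C\delta_{0}|A|,\qquad |J|\leq C|A|,\qquad |G|+|R|\leq C|A|^{2},\label{FGBounds}\\
|\mathcal{N}|\leq C\delta_{0}|D^{4}h|+C\eps|A|+C|A|\big(|A|+|D^{3}h|\big).\label{NBound}
\end{gather}

\subsection{List of constants}

The letters $c$ and $C$ denote positive constants that depend only on $H$, $a$, $b$, $G$ and $R$. They never depend on $\eps$, on the periods, or on the length of the time interval. They are also independent of $\delta_{0}$. The remaining constants are fixed in this order:
\begin{enumerate}
\item a weight $N$, in the proof of Proposition \ref{subsuper};
\item the small constant $\delta_{0}$ in \eqref{tame}, and a large minimal averaging length $\ell_{0}$;
\item the time $\tau_{0}=4\ell_{0}^{4}$, on which $C$ may depend from the conclusion of Proposition \ref{comparison} onward;
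\item the size $\delta$ of the data.
\end{enumerate}

\section{A one-sided Lyapunov functional}\label{lyapunovSection}

In this section we estimate the functional \eqref{muDef} along tame solutions. Its definition gives
\begin{equation}\label{muTrivial}
0\leq\mu(h)\leq\max\Delta h,\qquad |\mu(h)-\mu(\tilde h)|\leq\|\Delta h-\Delta\tilde h\|_{L^{\infty}}.
\end{equation}
We first construct a maximizer. It corresponds to the turning point of a semilinear elliptic problem, as in \cite{CR}.

\begin{proposition}\label{maximizer}
For $h\in C^{\infty}(\T)$, the supremum $\mu=\mu(h)$ is attained at a smooth positive $\rho$. The function $q=\Delta\rho/\rho$ satisfies
\begin{equation}\label{EL}
\Delta h=\mu+2\Delta q-q^{2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal{E}(q)=\Delta h-2\Delta q+q^{2}$, and let $\mu_{*}$ be the infimum of $\max\mathcal{E}(q)$ over smooth $q$. Integration over $\T$ shows that $\mu_{*}\geq0$. For $m>\mu_{*}$, the equation $\mathcal{E}(q)=m$ has a subsolution, and all large constants are supersolutions. It therefore has a smooth solution $q_{m}$.

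Since $\int q_{m}^{2}=m|\T|$, the functions $\Delta q_{m}$ are bounded in $L^{1}$ as $m\downarrow\mu_{*}$. In two dimensions this bounds $q_{m}$ in every $L^{s}$ with $s<\infty$, and then in every $C^{k}$ by elliptic regularity. A subsequence converges to a smooth $q$ with $\mathcal{E}(q)=\mu_{*}$.

Let $\lambda$ be the lowest eigenvalue of $-\Delta+q$, with eigenfunction $\rho>0$ normalized by $\int\rho=1$. Then $\mathcal{E}(q-s\rho)=\mu_{*}-2s\lambda\rho+s^{2}\rho^{2}$. If $\lambda\neq0$, a small $s$ with $s\lambda>0$ contradicts the definition of $\mu_{*}$. Hence $\Delta\rho=q\rho$. Finally, every competitor $\tilde\rho$ in \eqref{muDef} satisfies
\begin{equation}\nonumber
\int\tilde\rho\,\Delta h-\int\frac{(\Delta\tilde\rho)^{2}}{\tilde\rho}=\mu_{*}-\int\tilde\rho\Big(q-\frac{\Delta\tilde\rho}{\tilde\rho}\Big)^{2}.
\end{equation}
Thus $\mu=\mu_{*}$, and $\rho$ is a maximizer.
\end{proof}

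For the rest of this section we write $\av{f}=\int_{\T}\rho f$, so that
\begin{equation}\label{rule}
\av{\Delta f}=\av{qf}.
\end{equation}
We also set
\begin{equation}\nonumber
u=h-2q,\qquad B=D^{2}q,\qquad B^{\circ}=B-\tfrac12(\Delta q)I.
\end{equation}
By \eqref{EL}, $\Delta u=\mu-q^{2}$.

\begin{proposition}\label{identity}
We have
\begin{equation}\label{DDef}
\av{q(\Delta^{2}h+|\nabla h|^{2})}=\D,\qquad\text{where}\qquad\D=2\av{|D^{2}u|^{2}}+4\av{|B^{\circ}|^{2}}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{rule} and the equation $\nabla\Delta u=-2q\nabla q$,
\begin{equation}\nonumber
\av{q|\nabla u|^{2}}=\av{\Delta|\nabla u|^{2}}=2\av{|D^{2}u|^{2}}-4\av{q\nabla u\cdot\nabla q}.
\end{equation}
When we expand $|\nabla h|^{2}=|\nabla u+2\nabla q|^{2}$, the mixed terms cancel, and
\begin{equation}\label{nonlinearPart}
\av{q|\nabla h|^{2}}=2\av{|D^{2}u|^{2}}+4\av{q|\nabla q|^{2}}.
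\end{equation}
Next, \eqref{EL} and \eqref{rule} give $\av{q\Delta^{2}h}=\av{2q\Delta^{2}q-\Delta^{2}(q^{2})}$. The product rule gives
\begin{equation}\nonumber
2q\Delta^{2}q-\Delta^{2}(q^{2})=4|B|^{2}-2(\Delta q)^{2}-4\Delta|\nabla q|^{2}.
\end{equation}
In two dimensions $4|B|^{2}-2(\Delta q)^{2}=4|B^{\circ}|^{2}$. Therefore
\begin{equation}\label{linearPart}
\av{q\Delta^{2}h}=4\av{|B^{\circ}|^{2}}-4\av{q|\nabla q|^{2}}.
\end{equation}
Adding \eqref{nonlinearPart} and \eqref{linearPart} proves the claim.
\end{proof}

The quantity $\D$ contains neither $\Delta q$ nor any derivative of the weight, and the quasilinear terms involve both. We show next that $\D$ controls them nevertheless. Let
\begin{equation}\nonumber
y=\nabla\rho/\rho,\qquad z=|y|^{2},\qquad M=D^{2}\rho/\rho.
\end{equation}

\begin{proposition}\label{coercive}
There is an absolute constant $C$ such that
\begin{equation}\nonumber
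\mu^{2}+\av{q^{4}+|y|^{8}+|\nabla q|^{8/3}+|y|^{2}|\nabla q|^{2}+|B|^{2}+|A|^{2}+q^{2}|M|^{2}}\leq C\D.
\end{equation}
\end{proposition}

\begin{proof}
We have $\nabla y=M-y\otimes y$ and $\operatorname{tr}M=q$. The matrix $\rho(qI-M)=(\Delta\rho)I-D^{2}\rho$ is divergence free. Hence every $C^{1}$ vector field $X$ satisfies
\begin{equation}\label{parts}
\av{\operatorname{div}X+y\cdot X}=0,\qquad \av{M:\nabla X}=\av{q\operatorname{div}X}.
\end{equation}
Let $Z=\av{q^{4}}$ and $\Pi=\av{|\nabla q|^{8/3}}$.

We begin with $y$. We take $X=z^{3}y$ in the first identity and $X=z^{2}y$ in the second, finding
\begin{gather*}
\av{6z^{4}-6z^{2}\,y\cdot My}=\av{qz^{3}},\\
\av{z^{2}|M|^{2}+4z|My|^{2}-5z^{2}\,y\cdot My}=\av{q(qz^{2}+4z\,y\cdot My-5z^{3})}.
\end{gather*}
Where $y\neq0$, put $m=y\cdot My/z$. Then $|My|^{2}\geq zm^{2}$ and $|M|^{2}\geq m^{2}+(q-m)^{2}\geq2m^{2}-2qm$. The sum of the two integrands on the left is thus at least
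\begin{equation}\nonumber
z^{2}\Big(\tfrac14|M|^{2}+\tfrac{11}{2}(m-z)^{2}+\tfrac12z^{2}-\tfrac32qm\Big).
\end{equation}
It follows that $\av{z^{2}|M|^{2}+z^{4}}\leq C\av{|q|z^{2}(|q|+|M|+z)}$, and Young's inequality gives
\begin{equation}\label{yBound}
\av{z^{4}}\leq CZ,\qquad\text{and hence}\qquad\av{z|\nabla q|^{2}}\leq CZ+\Pi.
\end{equation}

We turn to the derivatives of $q$. The first identity in \eqref{parts} with $X=q|\nabla q|^{2/3}\nabla q$, followed by H\"older's inequality and \eqref{yBound}, gives
\begin{align*}
\Pi&\leq C\av{|q||\nabla q|^{2/3}|B|+|q||y||\nabla q|^{5/3}}\\
&\leq CZ^{1/4}\Pi^{1/4}\av{|B|^{2}}^{1/2}+CZ^{3/8}\Pi^{5/8}.
\end{align*}
Therefore $\Pi\leq CZ^{1/3}\av{|B|^{2}}^{2/3}+CZ$. The field $X=(\Delta q)\nabla q-B\nabla q$ has divergence $(\Delta q)^{2}-|B|^{2}=|B|^{2}-2|B^{\circ}|^{2}$, so the same identity gives
\begin{equation}\nonumber
\av{|B|^{2}}\leq4\av{|B^{\circ}|^{2}}+C\av{z|\nabla q|^{2}}\leq\D+C(Z+\Pi).
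\end{equation}
Combining the last two estimates with Young's inequality, we obtain
\begin{equation}\label{BBound}
\av{|B|^{2}}+\Pi+\av{z|\nabla q|^{2}}\leq C(\D+Z).
\end{equation}

We now bound $Z$. We have $\av{(q^{2}-\mu)^{2}}=\av{(\Delta u)^{2}}\leq\D$. The choice $X=(q^{3}/3-\mu q)y$, together with \eqref{BBound}, gives
\begin{equation}\nonumber
\tfrac23Z=\av{(q^{2}-\mu)(q^{2}+y\cdot\nabla q)}\leq C\D^{1/2}(\D+Z)^{1/2}.
\end{equation}
Thus $Z\leq C\D$, and $\mu^{2}\leq2Z+2\D\leq C\D$. The bound on $A=D^{2}u+2B$ follows. Finally, the second identity in \eqref{parts} with $X=q^{2}y$ gives
\begin{equation}\nonumber
\av{q^{2}|M|^{2}}\leq Z+C\av{|q||M|(|q|z+|y||\nabla q|)},
\end{equation}
and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proposition}\label{riccati}
If $\delta_{0}$ is small enough, there is a constant $C_{*}$ with the following property. If $h$ is tame on $[0,T]$ and $\mu(h(0))\leq1/\tau$ for some $\tau>0$, then
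\begin{equation}\label{muBound}
\mu(h(t))\leq C_{*}\Big(\frac{1}{\tau+t}+\eps^{2}\Big),\qquad 0\leq t\leq T.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{muTrivial}, the function $\mu(t)=\mu(h(t))$ is locally Lipschitz. Let $t$ be a point of differentiability, and let $\rho$ be the maximizer at time $t$. This $\rho$ is a competitor at all other times, so $\mu'=\int\rho\,\Delta h_{t}=\av{qh_{t}}$. With $\tilde H(p)=H(p)-|p|^{2}$, Proposition \ref{identity} gives
\begin{equation}\nonumber
\mu'=-\D-\av{q\tilde H(\nabla h)}+\av{q\mathcal{N}}.
\end{equation}
We estimate the last two terms by H\"older's inequality and Proposition \ref{coercive}.

Let $v=(D\tilde H)(\nabla h)$, so that $|\nabla v|\leq C\delta_{0}|A|$. Differentiating \eqref{EL} and using $\Delta\rho=q\rho$, we find
\begin{equation}\nonumber
\rho\,\partial_{i}\Delta h=2\big(\rho\,\Delta q_{i}-q_{i}\Delta\rho\big)=2\partial_{j}\big(\rho(q_{ij}-q_{i}y^{j})\big).
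\end{equation}
By \eqref{rule} and an integration by parts,
\begin{equation}\nonumber
\av{q\tilde H(\nabla h)}=\av{h_{ij}\partial_{j}v^{i}+v\cdot\nabla\Delta h}=\av{(h_{ij}-2q_{ij}+2q_{i}y^{j})\partial_{j}v^{i}}.
\end{equation}
This is at most $C\delta_{0}\D$ in absolute value.

In $\av{q\mathcal{N}}$ we move the outer derivatives onto $\rho q$:
\begin{equation}\nonumber
\av{q\mathcal{N}}=\av{F:(B+y\otimes\nabla q+\nabla q\otimes y+qM)}-\av{G\cdot(\nabla q+qy)}+\av{qR}+\eps\av{qJ}.
\end{equation}
By \eqref{FGBounds}, the first term is bounded by $C\delta_{0}\D$. Since $|G|\leq C\delta_{0}^{3/4}|A|^{5/4}$ and $|R|\leq C\delta_{0}^{1/2}|A|^{3/2}$, the next two are bounded by $C\delta_{0}^{1/2}\D$. The last is bounded by $C\eps\D^{3/4}$. For small $\delta_{0}$ we conclude that
\begin{equation}\nonumber
\mu'\leq-\tfrac12\D+C\eps^{4}\leq-c\mu^{2}+C\eps^{4}.
\end{equation}
For $C_{*}$ large, independently of $\tau$, the right-hand side of \eqref{muBound} is a supersolution of this inequality.
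\end{proof}

\section{The Hopf--Lax framework}\label{hopfSection}

Let $H^{*}$ be the Legendre transform of $H$. By (S1), $H^{*}(0)=0$ and $\frac14I\leq D^{2}H^{*}\leq I$. The Hopf--Lax formula
\begin{equation}\nonumber
S_{\tau}f(x)=\min_{x'\in\R^{2}}\Big\{f(x')+\tau H^{*}\Big(\frac{x-x'}{\tau}\Big)\Big\}
\end{equation}
gives the viscosity solution of $\varphi_{t}+H(\nabla\varphi)=0$ with Lipschitz data $f$. The operators $S_{\tau}$ form a semigroup, do not increase distances in $L^{\infty}$, and do not increase Lipschitz constants \cite[Sections 3.3 and 10.3]{Evans}. In this section we compare a tame solution with this semigroup.

We write $\bar f=e^{\ell^{2}\Delta}f=K*f$, where $K$ is the heat kernel of $\R^{2}$ at time $\ell^{2}$. We need three facts about these averages. First, the Cauchy--Schwarz inequality gives, for all $\ell>0$,
\begin{equation}\label{CS}
|D^{j}\bar f|\leq C\ell^{-j}\big(\overline{f^{2}}\big)^{1/2}.
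\end{equation}
Applying this to $q$ in \eqref{EL}, we obtain
\begin{equation}\label{superharmonic}
\Delta\bar h\leq\mu+C\ell^{-4}-\tfrac12\overline{q^{2}}.
\end{equation}

Second, let $\ell\geq1$ and $r=\ell^{1.01}$. On $\{|x|\leq r\}$ we have $|D^{j}K|\leq C\ell^{-j/2}K$. On $\{|x|\geq r\}$, the functions $|x|^{n}|D^{j}K|$ have integral and supremum smaller than any power of $\ell^{-1}$. We refer to contributions from this region as tails. In particular, for $0\leq f\leq C$,
\begin{equation}\label{tails}
|D^{j}K|*f\leq C\ell^{-j/2}\bar f+C\ell^{-10}.
\end{equation}

Third, if $w$ and its derivatives grow at most polynomially, then for $0<j<n$ and $k\geq1/\ell$,
\begin{equation}\label{hermite}
\overline{|D^{j}w|^{2}}\leq C\big(k^{2j}\,\overline{w^{2}}+k^{2j-2n}\,\overline{|D^{n}w|^{2}}\big),
\end{equation}
where $C$ depends on $n$. To see this, expand $w$ in Hermite polynomials about the point in question. All three quadratic forms are diagonal in the degree, and in degree $m$ we have $\overline{|D^{j}w|^{2}}=m(m-1)\cdots(m-j+1)(2\ell^{2})^{-j}\,\overline{w^{2}}$.

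We will let the averaging length depend on time. We call a smooth function $\ell(t)$ \emph{admissible} if
\begin{equation}\label{admissible}
\ell\geq\ell_{0},\qquad|(\ell^{4})'|\leq1,\qquad\eps\leq\ell^{-2},\qquad\mu(h(t))\leq C_{*}\ell^{-4}.
\end{equation}
Time derivatives of averages include the dependence on $\ell(t)$. We define
\begin{equation}\nonumber
\V=\overline{|\nabla h|^{2}}-|\nabla\bar h|^{2},\qquad E_{j}=\overline{|D^{j}h|^{2}},\qquad A_{*}(x,t)=\sup_{|x'-x|\leq r}|A(x',t)|.
\end{equation}

\begin{proposition}\label{averaged}
If $\delta_{0}$ is small and $\ell_{0}$ is large, then for $h$ tame and $\ell$ admissible,
\begin{gather}
\big|\partial_{t}\bar h+\overline{H(\nabla h)}\big|\leq C\big(E_{2}+\ell^{-1}\V+\ell^{-5}\big),\label{meanEq}\\
\partial_{t}E_{2}\leq-E_{4}+C\big(A_{*}+\ell^{-1/2}\big)E_{2}+C\ell^{-10}.\label{energyEq}
\end{gather}
\end{proposition}

\begin{proof}
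Fix a point $x$ and let $p=\nabla\bar h(x)$, so that $\V(x)=\overline{|\nabla h-p|^{2}}(x)$. By \eqref{CS}, $|D^{j+1}\bar h|\leq C\ell^{-j}\V^{1/2}$ for $j\geq1$. We average \eqref{hEq} and replace the coefficients $a(\nabla h)$ and $b(\nabla h)$ by $a(p)$ and $b(p)$. The resulting linear terms, together with $\Delta^{2}\bar h$ and $(\ell^{2})'\Delta\bar h$, are bounded by
\begin{equation}\nonumber
C|D^{4}\bar h|+C\ell^{-2}|D^{2}\bar h|\leq C\ell^{-3}\V^{1/2}\leq C(\ell^{-1}\V+\ell^{-5}).
\end{equation}
The replacement changes $F$ and $J$ by at most $C|\nabla h-p||A|$. By \eqref{tails} and $\eps\leq\ell^{-2}$, this contributes at most $C\ell^{-1}(\V+E_{2})+C\ell^{-10}$. The terms $G$ and $R$ contribute at most $CE_{2}+C\ell^{-10}$. This proves \eqref{meanEq}.

For \eqref{energyEq}, let $E=E_{2}+E_{3}+E_{4}$. By \eqref{hermite} with $w=A$ and $k=1$, we have $E\leq C(E_{2}+E_{4})$. In the following estimates $K$ is centered at $x$, and we omit tails of size $C\ell^{-10}$. Set $f=-\Delta^{2}h+\mathcal{N}$. By \eqref{NBound} and \eqref{tails},
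\begin{align*}
\int KA:D^{2}f&=\int f\big(K\Delta^{2}h+2\nabla K\cdot\nabla\Delta h+D^{2}K:A\big)\\
&\leq-\overline{(\Delta^{2}h)^{2}}+C\delta_{0}E_{4}+C(A_{*}+\ell^{-1/2})E.
\end{align*}
We apply the identity
\begin{equation}\nonumber
\int K\big(|D^{2}g|^{2}-(\Delta g)^{2}\big)=\int\nabla K\cdot\big(\Delta g\,\nabla g-D^{2}g\,\nabla g\big)
\end{equation}
first to $g=h_{ij}$ and then to $g=\Delta h$. This gives $\overline{(\Delta^{2}h)^{2}}\geq E_{4}-C\ell^{-1/2}E$.

For the Hamiltonian term, $2A:D^{2}(H(\nabla h))=DH(\nabla h)\cdot\nabla|A|^{2}+O(|A|^{3})$. After one integration by parts, its average is bounded by $C(A_{*}+\ell^{-1/2})E_{2}$. The variation of $\ell$ contributes $(\ell^{2})'\Delta E_{2}\leq C\ell^{-3}E_{2}$. Altogether,
\begin{equation}\nonumber
\partial_{t}E_{2}\leq-(2-C\delta_{0})E_{4}+C(A_{*}+\ell^{-1/2})(E_{2}+E_{4})+C\ell^{-10}.
\end{equation}
Since $A_{*}\leq C\delta_{0}$, this implies \eqref{energyEq}.
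\end{proof}

By (S1) and Taylor's formula,
\begin{equation}\label{jensen}
\tfrac12\V\leq\overline{H(\nabla h)}-H(\nabla\bar h)\leq2\V.
\end{equation}
The variance $\V$ does not decay with $\ell$ near a crease, so $\bar h$ is not an approximate classical solution. For a lower bound on $h$, however, we only need information at points where $\bar h$ is nearly touched from below. The next proposition shows that the front is very flat near such points.

\begin{proposition}\label{flat}
Let $h$ be tame and $\ell$ admissible, with $\ell_{0}$ large. Suppose that, at some time, $w$ is the difference of $h$ and an affine function of slope at most $C$, and that
\begin{equation}\label{touch}
\bar w(x_{0})=0,\qquad\bar w(x)\geq-\ell^{-2}-\ell^{-4}|x-x_{0}|^{2}\quad\text{for all }x\in\R^{2}.
\end{equation}
Then at $x_{0}$ we have
\begin{equation}\nonumber
\overline{w^{2}}\leq C\ell^{-3.94},\qquad A_{*}\leq\ell^{-1/2},\qquad E_{2}<\ell^{-3}.
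\end{equation}
\end{proposition}

\begin{proof}
Let $U_{n}$ be the disk of radius $nr$ about $x_{0}$, and let $m=\ell^{-4}r^{2}\geq\ell^{-2}$. By \eqref{superharmonic}, \eqref{admissible} and \eqref{touch}, there are constants $C$ and $C'$ such that
\begin{equation}\nonumber
v=\bar w-C\ell^{-4}|x-x_{0}|^{2}+C'm
\end{equation}
satisfies $v\geq0$ and $-\Delta v\geq\frac12\overline{q^{2}}$ in $U_{10}$. Moreover $v(x_{0})=C'm$. The mean value inequality and Green's formula give
\begin{equation}\label{L1small}
\int_{U_{10}}|\bar w|\leq Cmr^{2},\qquad\int_{U_{7}}q^{2}\leq C\int_{U_{8}}\overline{q^{2}}\leq Cm.
\end{equation}

We now remove the averaging. Let $g$ solve $\Delta g=\mu-q^{2}$ in $U_{7}$ with zero boundary values. The Green function of this disk has $L^{2}$ norm at most $Cr$ in either variable, so $\|g\|_{L^{2}}\leq Crm$. Let $w_{1}=2q+g$ in $U_{7}$ and $w_{1}=0$ elsewhere. Since $m^{1/2}\leq rm$, we have $\|w_{1}\|_{L^{2}}\leq Crm$ and $\|w_{1}\|_{L^{1}}\leq Cmr^{2}$.

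By \eqref{EL}, $w_{2}=w-w_{1}$ is harmonic in $U_{7}$. The kernel $K$ is radial, and $|w|\leq C(\ell+|x-x_{0}|)$. The mean value property and the estimate of the tails therefore give $|w_{2}|\leq2|\bar w_{2}|+C\ell^{-10}$ in $U_{5}$. With \eqref{L1small}, this yields $\int_{U_{5}}|w_{2}|\leq Cmr^{2}$, and hence $|w_{2}|\leq Cm$ in $U_{2}$. We conclude that
\begin{equation}\nonumber
\|w\|_{L^{2}(U_{2})}\leq Crm=C\ell^{-0.97}.
\end{equation}

The first claim follows because $K\leq C\ell^{-2}$. Since $|D^{8}w|\leq C$ by \eqref{tame}, the Gagliardo--Nirenberg inequality on unit disks gives $A_{*}\leq C(\ell^{-0.97})^{2/3}\leq\ell^{-1/2}$. Finally, \eqref{hermite} with $j=2$, $n=18$ and $k=\ell^{1/8}$ gives $E_{2}\leq C\ell^{-3.44}<\ell^{-3}$.
\end{proof}

We now introduce the corrected averages
\begin{equation}\nonumber
\Theta^{+}=\bar h+NE_{2},\qquad\Theta^{-}=\bar h-\ell^{3/8}\min\{E_{2},\ell^{-3}\}.
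\end{equation}

\begin{proposition}\label{subsuper}
The constants $N$, $\delta_{0}$ and $\ell_{0}$ can be chosen so that the following hold for $h$ tame and $\ell$ admissible.
\begin{enumerate}
\item[(a)] At every point, $\partial_{t}\Theta^{+}+H(\nabla\Theta^{+})\leq C\ell^{-5}$.
\item[(b)] Let $\varphi\in C^{2}(\R^{2})$ satisfy $D^{2}\varphi\geq-\ell(t)^{-4}I$, and suppose that $\Theta^{-}(\cdot,t)-\varphi$ has a global minimum at $x_{0}$. Then $\Theta^{-}$ is smooth near $(x_{0},t)$, and $\partial_{t}\Theta^{-}+H(\nabla\Theta^{-})\geq-C\ell^{-65/16}$ at that point.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{tails}, $|\nabla E_{2}|\leq C\ell^{-1/2}E_{2}+C\ell^{-10}$. Combining this with \eqref{meanEq}, \eqref{energyEq} and \eqref{jensen}, for $\ell$ large depending on $N\geq1$, we find
\begin{multline}\nonumber
\partial_{t}\Theta^{+}+H(\nabla\Theta^{+})\leq-\big(\tfrac12-C\ell^{-1}\big)\V-NE_{4}\\
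+\big(C'+CN(\delta_{0}+\ell^{-1/2})\big)E_{2}+CN\ell^{-5},
\end{multline}
with $C$ and $C'$ independent of $N$. Applying \eqref{hermite} to $\nabla h-\nabla\bar h(x)$ gives $E_{2}\leq C(k^{2}\V+k^{-4}E_{4})$. We fix $k$ small and then $N$ large, so that $2C'E_{2}\leq\frac14\V+NE_{4}$ whenever $\ell\geq1/k$. Taking $\delta_{0}$ small and $\ell_{0}$ large then proves (a).

For (b), the function $\Theta^{-}$ has Lipschitz constant at most $C$, so $|\nabla\varphi(x_{0})|\leq C$. Also $0\leq\bar h-\Theta^{-}\leq\ell^{-2}$. It follows that
\begin{equation}\nonumber
w=h-\bar h(x_{0})-\nabla\varphi(x_{0})\cdot(x-x_{0})
\end{equation}
satisfies \eqref{touch}. By Proposition \ref{flat}, $\Theta^{-}=\bar h-\ell^{3/8}E_{2}$ near $(x_{0},t)$, and $A_{*}\leq\ell^{-1/2}$ at that point. There \eqref{meanEq}, \eqref{energyEq} and \eqref{jensen} give
\begin{equation}\nonumber
\partial_{t}\Theta^{-}+H(\nabla\Theta^{-})\geq\ell^{3/8}E_{4}-C(\V+E_{2}+\ell^{-5}).
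\end{equation}
We have $\V\leq\overline{|\nabla w|^{2}}$. We use \eqref{hermite} with $n=4$, $j\in\{1,2\}$ and $k=\lambda\ell^{-1/16}\leq1$, obtaining
\begin{equation}\nonumber
\V+E_{2}\leq C\lambda^{2}\ell^{-1/8}\,\overline{w^{2}}+C\lambda^{-6}\ell^{3/8}E_{4}.
\end{equation}
For a large fixed $\lambda$ the last term is absorbed. The remaining term is at most $C\ell^{-4.065}\leq C\ell^{-65/16}$.
\end{proof}

The exponent $65/16$ exceeds $4$, and this makes the errors integrable when $\ell^{4}$ is proportional to time. Recall that $\tau_{0}=4\ell_{0}^{4}$.

\begin{proposition}\label{comparison}
Let $h$ be tame on $[0,T]$, with $\mu(h(0))\leq1/\tau_{0}$ and $\eps^{2}\leq1/\tau_{0}$. Then for $0\leq t_{1}<t_{2}\leq T$,
\begin{equation}\label{HLestimate}
\|h(t_{2})-S_{t_{2}-t_{1}}h(t_{1})\|_{L^{\infty}}\leq C\big(1+\eps^{2}(t_{2}-t_{1})\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\tau=t_{2}-t_{1}$, and define $\ell$ on $[t_{1},t_{2}]$ by
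\begin{equation}\nonumber
\ell(t)^{-4}=\frac{1}{\tau_{0}+t-t_{1}}+\frac{1}{\tau_{0}+t_{2}-t}+\eps^{2}.
\end{equation}
By Proposition \ref{riccati}, $\ell$ is admissible. Furthermore,
\begin{equation}\nonumber
\int_{t_{1}}^{t_{2}}\ell^{-5}\,dt\leq\int_{t_{1}}^{t_{2}}\ell^{-65/16}\,dt\leq C(1+\eps^{2}\tau).
\end{equation}
At both endpoints $\ell^{4}\leq\tau_{0}$, so $|\Theta^{\pm}-h|\leq C$ there.

Along any straight path with velocity $v$, Proposition \ref{subsuper}(a) gives $\frac{d}{dt}\Theta^{+}\leq H^{*}(v)+C\ell^{-5}$. Integrating and minimizing over $v$, we obtain $h(t_{2})\leq S_{\tau}h(t_{1})+C(1+\eps^{2}\tau)$.

For the opposite inequality, fix $x$ and let
\begin{equation}\nonumber
\varphi(x',t)=-(\tau_{0}+t_{2}-t)H^{*}\Big(\frac{x-x'}{\tau_{0}+t_{2}-t}\Big).
\end{equation}
Then $\varphi_{t}+H(\nabla\varphi)=0$ and $D^{2}\varphi\geq-\ell^{-4}I$. The minimum $m(t)$ of $\Theta^{-}-\varphi$ over $x'\in\R^{2}$ is attained, and it is Lipschitz in $t$. At a time of differentiability, evaluation at a minimum point and Proposition \ref{subsuper}(b) give
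\begin{equation}\nonumber
m'=\partial_{t}\Theta^{-}-\varphi_{t}=\partial_{t}\Theta^{-}+H(\nabla\Theta^{-})\geq-C\ell^{-65/16}.
\end{equation}
Now $m(t_{2})\leq h(x,t_{2})+C$ and $m(t_{1})\geq S_{\tau+\tau_{0}}h(t_{1})(x)-C$. Since $|\nabla h|\leq1$, we also have $S_{\tau_{0}}h(t_{1})\geq h(t_{1})-C$, and so $S_{\tau+\tau_{0}}h(t_{1})\geq S_{\tau}h(t_{1})-C$. This completes the proof.
\end{proof}

\section{Inductive argument and global existence}\label{inductionSection}

We first show that a tame solution with small data has a much smaller slope than \eqref{tame} requires. The theorem then follows by induction over unit time intervals.

\begin{proposition}\label{slope}
For all sufficiently small $\delta>0$ the following holds. If $h$ is tame on $[0,T]$ and
\begin{equation}\nonumber
\|\nabla h(0)\|_{C^{1}}\leq\delta,\qquad\eps\log(2+\min\{L,T\})\leq\delta,
\end{equation}
then \eqref{HLestimate} holds, and $\|\nabla h(t)\|_{L^{\infty}}\leq C|\log\delta|^{-1/6}$ on $[0,T]$.
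\end{proposition}

\begin{proof}
We have $\eps\leq2\delta$ and $\mu(h(0))\leq2\delta$. Thus Proposition \ref{comparison} applies for small $\delta$, and Proposition \ref{riccati} gives $\mu(h(t))\leq C\delta$.

We begin with a property of the semigroup. If $f$ is bounded and continuous, and $\|f-g\|_{L^{\infty}}\leq e$ for a Lipschitz function $g$, then
\begin{equation}\label{lipGain}
\operatorname{Lip}S_{\tau}f\leq\operatorname{Lip}g+2\sqrt{e/\tau}.
\end{equation}
Indeed, $S_{\tau}f$ is semiconcave. At a point $x$ of differentiability its gradient is $p=DH^{*}((x-x')/\tau)$, where $x'$ is a minimizer. If $p\neq0$, we compare $x'$ with $x'+\lambda p/|p|$ and use $D^{2}H^{*}\leq I$. This gives $\lambda|p|\leq\lambda\operatorname{Lip}g+2e+\lambda^{2}/(2\tau)$, and optimizing over $\lambda>0$ gives \eqref{lipGain}.

We next bound the slope on large scales. Let $\Lambda(\tau)=\sup_{0\leq t\leq T}\operatorname{Lip}S_{\tau}h(t)$. By \eqref{HLestimate}, $h(t)$ lies within $C(1+\eps^{2}\tau)$ of $S_{2\tau}h(t-2\tau)$ if $t>2\tau$, and of $S_{t}h(0)$ otherwise. Hence \eqref{lipGain} gives
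\begin{equation}\nonumber
\Lambda(\tau)\leq\max\{\Lambda(2\tau),\delta\}+C(\tau^{-1/2}+\eps),
\end{equation}
and $\Lambda(2\tau)$ may be omitted if $2\tau\geq T$. Taking $g$ constant in \eqref{lipGain} also gives $\Lambda(\tau)\leq C\sqrt{L/\tau}$. Starting from any $\tau\geq1$, we iterate $n$ times, where $n$ is the least integer with $2^{n}\geq2+\min\{L,T\}$. The result is
\begin{equation}\nonumber
\Lambda(\tau)\leq\delta+C\tau^{-1/2}+C\eps n\leq C(\delta+\tau^{-1/2}).
\end{equation}
We take $\tau=\delta^{-2}$ and use \eqref{HLestimate} once more. Each $h(t)$ then lies within a distance $C$ of a function with Lipschitz constant $C\delta$, so
\begin{equation}\label{oscillation}
|h(x,t)-h(x',t)|\leq C+C\delta|x-x'|.
\end{equation}

Finally we descend to small scales, by a quantitative form of Liouville's theorem for superharmonic functions in the plane. Fix $t$, and let $h^{s}=e^{s\Delta}h(t)$ and $Q^{s}=e^{s\Delta}q^{2}$. By \eqref{superharmonic}, $\partial_{s}h^{s}\leq C\delta+Cs^{-2}-\frac12Q^{s}$. Integrating and using \eqref{oscillation}, we obtain
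\begin{equation}\nonumber
\int_{1}^{1/\delta}Q^{s}\,ds\leq C.
\end{equation}
The formula for the two-dimensional heat kernel shows that $sQ^{s}$ is nondecreasing in $s$. With $\omega=|\log\delta|^{-1}$, it follows that $sQ^{s}\leq C\omega$ for $0<s\leq\delta^{-1/2}$.

Let $s_{0}=\omega^{1/3}$ and $s_{1}=\frac12\delta^{-1/2}$. For $s\leq s_{1}$, \eqref{EL} and \eqref{CS} give
\begin{align*}
|\partial_{s}\nabla h^{s}|=|\nabla e^{s\Delta}(2\Delta q-q^{2})|&\leq Cs^{-3/2}(Q^{s})^{1/2}+Cs^{-1/2}Q^{2s}\\
&\leq C\omega^{1/2}s^{-2}+C\omega s^{-3/2}.
\end{align*}
Therefore $|\nabla h^{s_{0}}-\nabla h^{s_{1}}|\leq C\omega^{1/6}$. By \eqref{tame}, $|\nabla h-\nabla h^{s_{0}}|\leq Cs_{0}^{1/2}=C\omega^{1/6}$. By \eqref{oscillation}, $|\nabla h^{s_{1}}|\leq C\delta^{1/4}$. Adding these three bounds proves the proposition.
\end{proof}

We can now state the general form of our result.

\begin{theorem}\label{technical}
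Assume (S1)--(S3). There is a constant $C$, and for every $\eta>0$ there is $\delta>0$, both independent of $\eps$, $L_{1}$, $L_{2}$ and $T$, with the following property. Let $0<T\leq\infty$ and $h_{0}\in C^{\infty}(\T)$, and suppose that
\begin{equation}\nonumber
\|\nabla h_{0}\|_{C^{4}}\leq\delta,\qquad\eps\log(2+\min\{L,T\})\leq\delta.
\end{equation}
Then \eqref{hEq} has a unique smooth solution on $[0,T)$ with data $h_{0}$, and for $0\leq t<T$,
\begin{equation}\nonumber
\|\nabla h(t)\|_{C^{3}}\leq\eta,\qquad\|h(t)-S_{t}h_{0}\|_{L^{\infty}}\leq C(1+\eps^{2}t).
\end{equation}
\end{theorem}

\begin{proof}
We take $\delta\leq\delta_{0}$. Our inductive hypothesis, for an integer $0\leq n<T$, is that the solution exists on $[0,n]$ and that $\|\nabla h(j)\|_{C^{4}}\leq\delta_{0}$ for $j=0,\dots,n$. It holds for $n=0$.

Under this hypothesis, we apply Proposition \ref{local} at each of the times $0,\dots,n$. The solution then exists on $[0,n+2]$ and is tame on $[1,n+2]$. The same proposition gives $\|\nabla h(t)\|_{C^{3}}\leq C_{3}\delta$ on $[0,1]$. We may therefore apply Proposition \ref{slope} on $[1,n+2]$, with a fixed multiple of $\delta$ in place of $\delta$. On that interval,
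\begin{equation}\nonumber
\|\nabla h(t)\|_{L^{\infty}}\leq C|\log\delta|^{-1/6},\qquad\|\nabla h(t)\|_{C^{5}}\leq C_{5}\delta_{0}.
\end{equation}
By interpolation, $\|\nabla h(t)\|_{C^{4}}\leq\min\{\delta_{0},\eta\}$ on $[1,n+2]$, provided $\delta$ is small. This requirement on $\delta$ does not depend on $n$, so the induction closes. Taking also $C_{3}\delta\leq\eta$, we obtain the first estimate.

For the second, we have $|h(t)-h_{0}|+|S_{t}h_{0}-h_{0}|\leq C$ for $t\leq1$. For $t>1$ we use \eqref{HLestimate} with $t_{1}=1$, together with the fact that $S_{t-1}$ does not increase distances in $L^{\infty}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We apply Theorem \ref{technical}, with $T=\infty$, to the equation of Section \ref{formulaSection}. We may assume $\eta$ is so small that the cutoff of $H$ is never reached. Then $Y=-t+2\beta h(x,\beta t)$ solves \eqref{FS}. The cutoff is not reached by $\nabla S_{t}h_{0}$ either. Hence $-t+2\beta S_{\beta t}h_{0}$ is the viscosity solution of $Y_{t}+(1+|\nabla Y|^{2})^{1/2}=0$ with data $Y_{0}$, and this solution is $Y^{H}$.
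\end{proof}

\begin{remark}
\begin{enumerate}
\item If no restriction is placed on the periods, Theorem \ref{technical} gives the conclusions of Theorem \ref{main} for times up to $\exp(c/|\alpha-1|)$ when $\alpha$ is close to $1$.

\item When $\alpha=1$, periodicity is not needed for existence. Given $Y_{0}$ on $\R^{2}$ with $\|\nabla Y_{0}\|_{C^{4}}$ small, we multiply $Y_{0}-Y_{0}(0)$ by a cutoff $\chi(x/n)$ and extend periodically. This increases the norm of the gradient by at most a fixed factor. Our estimates are uniform in $n$, so a subsequence converges locally to a global solution on $\R^{2}$ with the same bounds.

\item Restoring the flame thickness $\nu$, the law at $\alpha=1$ reads $V=1+\beta\nu^{3}\Delta_{\Sigma}\kappa+P(\nu\kappa,\nu^{2}\mathcal{G})$. Fix a smooth periodic initial front whose slope is small, with no condition on its higher derivatives. We rescale space and time by $\nu$ and apply Theorem \ref{main}. For all small $\nu$ the solution is global, and $|Y-Y^{H}|\leq C\nu$ for all time, including after creases have formed.

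\item If $\psi$ solves \eqref{KS}, then $h=\lambda^{2}\psi(\lambda x,\lambda^{4}t)$ solves \eqref{hEq} with $H=|p|^{2}$, $J=-\Delta h$, $F=G=R=0$ and $\eps=\lambda^{2}$, on a torus of size $L/\lambda$. For any smooth data and any periods, the hypotheses of Theorem \ref{technical} hold with $T=\infty$ once $\lambda$ is small. For the weakly nonlinear model, the smallness conditions can thus be removed by scaling.
\end{enumerate}
\end{remark}

\section{Conclusion}\label{conclusion}

Near the threshold of instability, coordinate-free flame surfaces of small slope exist for all time, even when exponentially many modes are linearly growing. Their position agrees with Huygens' construction up to a bounded error and a drift of speed $O((\alpha-1)^{2})$.

Several questions remain. The restriction on the periods is used only in the dyadic iteration in Proposition \ref{slope}, and we have not determined whether some such restriction is necessary when $\alpha>1$. We do not treat steep fronts or closed expanding flames, for which an intrinsic version of \eqref{muDef} would be the natural tool. Finally, the sign in Proposition \ref{identity} comes from the inequality $(\Delta q)^{2}\leq2|D^{2}q|^{2}$. This holds for the physical case of surfaces in $\R^{3}$, but fronts of higher dimension would require a further idea.

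\end{document}
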